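\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Zin}{Z_{\mathrm{in}}}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Sublinearly Many Concurrent Normals]{On Convex Bodies with Sublinearly Many Concurrent Normals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Concurrent Normals, Convex Bodies, Height Functions, Focal Sets}
\subjclass[2020]{Primary 52A20; Secondary 53A07, 58K05}

\begin{abstract}
We construct real-analytic convex bodies in $\R^n$ such that no point lies on more than $13\,n^{0.95}$ normals to the boundary. The concurrent normals conjecture predicts a point on $2n$ normals. Our result shows that there is no linear lower bound of any kind.
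\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the number of normals to a convex body in $\R^n$ which are forced to pass through a common point is of smaller order than $n$, by a power of $n$. For a convex body $K$ with smooth boundary and a point $P\in\R^n$, let $N(K,P)$ be the number of points of $\partial K$ whose normal line contains $P$. Our main result is:

\begin{theorem}
\label{main}
For every $n\geq 3$ there are convex bodies $K\subset\R^n$, with real-analytic, positively curved boundary and arbitrarily $C^\infty$-close to the unit ball, such that:
\begin{itemize}
\item[\textbf{A.}] $N(K,P)\leq 13\,n^{0.95}$ for every $P\in\R^n$.
\smallskip
\item[\textbf{B.}] The same inequality holds for every smooth convex body sufficiently $C^\infty$-close to $K$.
\end{itemize}
\end{theorem}

The background to this theorem is the \emph{concurrent normals conjecture}, Problem A3 in \cite{CFG}. It asserts that every convex body in $\R^n$ has an interior point lying on the normals from $2n$ distinct boundary points, as the center of an ellipsoid with unequal axes does. Heil proved it for $n\leq3$ in \cite{HeI, HeII}, and Pardon proved it for $C^{1,1}$ bodies in $\R^4$ in \cite{Pa}. In high dimensions, the underlying problem is the order of growth of
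\[
\mathcal N(n)=\min_K\ \sup_{P\in\R^n}N(K,P),
\]
where $K$ ranges over smooth convex bodies. The bounds in the literature are $6\leq \mathcal N(n)\leq 2n$. Linear lower bounds do hold for centrally symmetric bodies and for polytopes, so one might expect the conjecture to have the right order of magnitude even if its constant were wrong. Theorem \ref{main} shows that it does not:

\begin{corollary}
$\mathcal N(n)=O(n^{0.95})$. In particular, for every $c>0$, the concurrent normals conjecture with $cn$ in place of $2n$ is false in all sufficiently high dimensions, even if the point is allowed to lie outside the body.
\end{corollary}

Our strategy has a loose parallel in Hoisington's extension of the Chern--Lashof theorems \cite{CL} to complex projective manifolds in \cite{Ho}. There, the average number of normals through a point is studied by lifting a manifold through the Hopf fibration. The lift keeps the principal curvatures of the base, the fibre is one additional principal direction, and normals become critical points of linear height functions. We also lift along a map whose fibres are round spheres and compare height functions above and below. Since we need a bound at every point rather than an average, we must control the focal points of the fibres, which an average does not see.

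The proof has three steps. The first is a comparison: a lift creates no normals through $P$ unless $P$ is a focal point of a fibre. The second is an explicit function on $S^6$ which can be lifted in three directions, and whose three focal sets have no common point. Lifting it triples the available dimensions while only doubling the normals they contribute. By itself, this would only improve the constant in $2n$.

The third step, which gives the power saving, is to iterate. The obstacle is that the fibres of a lift must shrink to points somewhere. On a very small fibre a smooth function is nearly quadratic, so it behaves like an ellipsoid and nothing is saved. We show that each such failure is detected by a degenerate critical point at the preceding stage. A weighted count of critical points then shows that only a small proportion of the fibres can fail at once.

The paper is arranged as follows. Section \ref{background} reviews earlier work and translates the problem into one about height functions. Section \ref{lifts} proves the comparison for lifts. Section \ref{sixsphere} constructs the function on $S^6$. Section \ref{iteration} carries out the iteration and proves Theorem \ref{main}.

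Convergence of functions always means $C^\infty$ convergence on compact sets. Solutions of equations are real unless we say otherwise.

\section{Concurrent Normals and the Critical Points of Height Functions}
\label{background}

The normals through $P$ correspond to the critical points of the squared distance from $P$ on $\partial K$, and the known lower bounds come from critical point theory. For a centrally symmetric body, the Lusternik--Schnirelmann theorem on $\R P^{n-1}$ gives $2n$ normals through the center. For general bodies, the work of Heil gives a point on six normals when $n\geq 3$; see \cite{CFG}. Pardon's proof in dimension four constructs a retraction of $K$ onto $\partial K$ from the assumption that the conjecture fails.

Martinez-Maure \cite{MM} and Grebennikov and Panina \cite{GP} located points with six normals near, or on, almost every normal line, under mild hypotheses. Panina and Siersma extended this to immersed manifolds in \cite{PS}. Nasonov, Panina and Siersma proved in \cite{NPS} that every polytope has an interior point on $2n+2$ normals, and Nasonov and Panina obtained $2n+4$ for generic simple polytopes of dimension at least three in \cite{NP}. Dimitroglou Rizell and Evans discuss the conjecture as a problem on Lagrangian intersections in \cite{DE}. It is still stated as a conjecture in \cite{Si}, and we know of no published upper bound for $\mathcal N(n)$ below $2n$.

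We will work with support functions, as in \cite{MM}, by means of the following standard observation:

\begin{proposition}
\label{support}
Let $h$ be a smooth function on $S^{n-1}$. For small $\eta>0$, $1+\eta h$ is the support function of a smooth, positively curved convex body $K$. The number $N(K,\eta P)$ is the number of critical points of $h-\langle P,\cdot\rangle$ on $S^{n-1}$.
\end{proposition}

\begin{proof}
For small $\eta$, the form $(1+\eta h)\,\mathrm{Id}+\eta\nabla^2h$ is positive definite. Therefore $K$ exists, and its boundary point with outer normal $u$ is $(1+\eta h(u))u+\eta\nabla h(u)$; see \cite[\S 2.5]{Sc}. The normal line there is $\eta\nabla h(u)+\R u$. It contains $\eta P$ exactly when $\nabla h(u)$ is the component of $P$ orthogonal to $u$.
\end{proof}

We will count critical points with multiplicity. The \emph{multiplicity} of a zero of a smooth map $\Phi:\R^k\to\R^k$ is the dimension of its local algebra, that is, of the ring of smooth germs at that point modulo the components of $\Phi$. A zero is \emph{simple}, of multiplicity $1$, when $d\Phi$ is invertible there. For $k=1$ the multiplicity is the order of vanishing.

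The local algebra does not change if we solve some of the equations for some of the unknowns by the implicit function theorem and substitute in the rest. We call this \emph{elimination}. If $\Phi$ is analytic and the zero is isolated among the complex zeros, the multiplicity is finite and equals the number of nearby complex preimages of a small regular value \cite[\S5]{AGV}. We also need the following well-known semicontinuity property:

\begin{lemma}
\label{semicont}
Let $\Phi_\nu\to\Phi$, and let $\xi$ be a zero of $\Phi$ of multiplicity $\ell<\infty$. If $A_\nu$ are sets of zeros of $\Phi_\nu$ which shrink to $\xi$, then the total multiplicity of $A_\nu$ is at most $\ell$ for large $\nu$.
\end{lemma}

\begin{proof}
We may assume the $A_\nu$ are finite, and it is enough to treat a subsequence of any given subsequence. Choosing one which converges rapidly, we can write $\Phi_\nu=\Phi(\cdot,2^{-\nu})$ near $\xi$, for a smooth family $\Phi(\cdot,t)$ with $\Phi(\cdot,0)=\Phi$.

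Let $f_1=1,\dots,f_\ell$ be polynomials spanning the local algebra of $\Phi$. By the Malgrange preparation theorem \cite[Ch.~IV]{GG}, the product of any coordinate function with any $f_i$ is congruent, modulo the components of $\Phi(\cdot,t)$, to a sum $\sum c_j(t)f_j$. These finitely many identities hold on a fixed neighborhood of $(\xi,0)$. For large $\nu$, every polynomial is therefore congruent near $A_\nu$ to a linear combination of the $f_j$, modulo $\Phi_\nu$.

Polynomials have arbitrary jets at finitely many points. Hence the local algebras at the points of $A_\nu$, truncated at any order, have total dimension at most $\ell$. Nakayama's lemma removes the truncation.
\end{proof}

Let $H$ be a smooth function on $\R^k$. The critical points of $H-\langle P,\cdot\rangle$ on the sphere $|\xi|^2=\sigma>0$ correspond to the solutions $(\xi,\lambda)$ of
\begin{equation}
\label{lagrange}
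\nabla H(\xi)-\lambda\xi=P,\qquad |\xi|^2=\sigma.
\end{equation}
We call $\sigma$ the \emph{level}. It is $1$ unless another value is specified. We write $Z(H,P)$ for the total multiplicity of the solutions at level $1$.

\begin{lemma}
\label{far}
If $H_\nu\to H$ and $|P_\nu|\to\infty$, then $Z(H_\nu,P_\nu)\leq2$ for large $\nu$, and $|\lambda|\to\infty$ at the solutions.
\end{lemma}

\begin{proof}
Divide the first equation by $|P_\nu|$ and use $\lambda/|P_\nu|$ as an unknown. The solutions are then bounded. Along subsequences the systems converge to \eqref{lagrange} with $H=0$ and $|P|=1$. This has two simple solutions, with $\lambda=\pm1$, so Lemma \ref{semicont} applies.
\end{proof}

\section{Lifting Height Functions to Spheres of Higher Dimension}
\label{lifts}

We begin with the functions that can be lifted:

\begin{definition}[Marked Functions]
A \emph{marked function} is a function of the form $H(w,x_1,\dots,x_r)=\widehat H(w,x_1^2,\dots,x_r^2)$, where $\widehat H(w,s_1,\dots,s_r)$ is smooth. The $x_j$ are its \emph{marked coordinates}. We put $\mu_j=2\,\partial\widehat H/\partial s_j-\lambda$, so that the $x_j$-component of \eqref{lagrange} is $\mu_jx_j=P_j$.

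A solution of \eqref{lagrange} is \emph{resonant} for $x_j$ if $\mu_j=0$. The total multiplicity of these solutions is denoted $m_j(P)$, and $x_j$ is \emph{active} at $P$ if $m_j(P)>0$.
\end{definition}

Fix a marked coordinate $x_j$ and let $v$ denote all the other coordinates. Write $H=F(v,x_j^2)$ and $P=(p,P_j)$. Consider the following system in the unknowns $(v,s,\lambda)$:
\begin{equation}
\label{base}
\nabla_vF(v,s)-\lambda v=p,\qquad |v|^2+s=\sigma,\qquad 2F_s(v,s)-\lambda=\mu.
\end{equation}
When $\mu=0$ we call it the \emph{resonance system} of $x_j$. A solution is \emph{admissible} if $s\geq0$.

\begin{definition}[Regular Functions and Blocks]
A marked function is \emph{regular at level} $\sigma\geq0$ if, for every marked coordinate and every $p$, the resonance system has at most one admissible solution, and that solution is simple. It is \emph{regular} if this holds at level $1$. It is a \emph{block} if this holds at every level $\sigma\geq0$.
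\end{definition}

\begin{example}
\label{quadratic}
A marked quadratic form $\frac12\langle T\xi,\xi\rangle$ with distinct eigenvalues is a block. The axis of $x_j$ is an eigenspace, and the resonance system says that $\lambda$ is its eigenvalue. Then $v$ is determined by an invertible linear equation, and $s=\sigma-|v|^2$.
\end{example}

\begin{remark}
\label{restriction}
Multiplicities, resonance and regularity at level $\sigma$ depend only on the restriction of $\widehat H$ to the hypersurface $|w|^2+\sum s_j=\sigma$. Indeed, adding $(|w|^2+\sum s_j-\sigma)\varphi$ to $\widehat H$ is compensated by adding $2\varphi$ to $\lambda$.
\end{remark}

Suppose $H$ is regular and the resonance system of $x_j$ has an admissible solution. Near that solution, \eqref{base} defines $(v,s,\lambda)$ as smooth functions of $(\mu,p)$. We write $s=S(\mu,p)$, or $S(\mu)$ when $p$ is fixed.

\begin{lemma}
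\label{resonant}
Let $H$ be regular.
\begin{itemize}
\item[\textbf{A.}] No solution of \eqref{lagrange} is resonant for two marked coordinates.
\item[\textbf{B.}] If $x_j$ is active at $P$, then $m_j(P)=2+\ord_0S$. Thus $m_j(P)=2$ if $S(0)>0$, and $m_j(P)\geq3$ if $S(0)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $\mu_i=\mu_j=0$ at a solution, so that $P_i=0$. If $x_i\neq0$, changing its sign gives a second admissible solution of the resonance system of $x_j$. If $x_i=0$, the equation $\mu_ix_i=0$ in that system has zero differential. Both contradict regularity, which proves Part A.

For Part B, eliminating $(v,s,\lambda)$ leaves the equations $\mu x_j=0$ and $x_j^2=S(\mu)$. If $S(0)>0$, they have two simple solutions with $\mu=0$. If $S$ vanishes to order $k\geq1$, the local algebra at the origin has basis $1,x_j,\mu,\dots,\mu^k$. It is infinite-dimensional if $k=\infty$.
\end{proof}

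Now let $H$ be regular and let $\psi$ be a block on $\R^a$. The \emph{lift of $H$ along $x_j$ by $\psi$} is
\[
H_\tau(v,X)=F(v,|X|^2)+\tau\psi(X),\qquad X\in\R^a,
\]
where $\tau>0$ is small. Its marked coordinates are those of $H$ other than $x_j$, which we call \emph{old}, and those of $\psi$, which we call \emph{new}.

The function $H_0$ is the pull-back of $H$ by $(v,X)\mapsto(v,|X|)$, whose fibres are round spheres. At a critical point, the directions tangent to the fibre are eigenvectors of the Hessian with eigenvalue $\mu_j$. Resonance therefore means that the point through which we count normals is a focal point in the direction of a fibre, and $S(0)$ is the squared radius of that fibre.

If we adjoin $s$ and $\mu$ to the unknowns, the equations \eqref{lagrange} for $H_\tau$ at $(p,q)$ become \eqref{base} together with
\begin{equation}
\label{fibre}
\mu X+\tau\nabla\psi(X)=q,\qquad |X|^2=s.
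\end{equation}
The equations for $H$ at $(p,|q|)$ are \eqref{base} together with $\mu x_j=|q|$ and $x_j^2=s$. This gives the basic correspondence between a function and its lift:

\begin{itemize}
\item[$(*)$] Where $\mu\neq0$, eliminating $X$ from the system for $H_0$ and $x_j$ from the system for $H$ leaves the same equations, namely \eqref{base} and $s=|q|^2/\mu^2$. The solutions with $\mu\neq 0$ therefore correspond bijectively, with equal multiplicities. The same holds for the resonance systems of an old coordinate.
\end{itemize}

\begin{proposition}
\label{regularlift}
$H_\tau$ is regular for all sufficiently small $\tau>0$.
\end{proposition}

\begin{proof}
Suppose not. Then there are a marked coordinate $x_i$, a sequence $\tau_\nu\to0$, and right-hand sides for which the resonance system of $x_i$ has two admissible solutions, or one which is not simple. Admissible solutions and their right-hand sides are bounded, so we may assume they converge. By Lemma \ref{semicont}, it is enough to find a limiting system whose admissible solution is unique and simple.

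If $x_i$ is old, the limit is the resonance system of $x_i$ for $H_0$. At an admissible solution we have $\mu\neq0$, since otherwise putting $x_j=|X|$ would contradict Lemma \ref{resonant}.A. The solution is then unique and simple, by $(*)$ and the regularity of $H$.

If $x_i$ is new, write $X=(V,x_i)$ and $\psi=G(V,x_i^2)$. The resonance system consists of \eqref{base} and
\[
\mu V+\tau_\nu\nabla_VG(V,t)=q'_\nu,\qquad |V|^2+t=s,\qquad \mu+2\tau_\nu G_t(V,t)=0.
\]
At an admissible solution, $\mu$ and $q'_\nu$ are $O(\tau_\nu)$. Hence $(v,s,\lambda)$ tends to the unique admissible solution of the resonance system of $x_j$ at $p=\lim p_\nu$, and we may eliminate these unknowns. With $l=-\mu/\tau_\nu$, we are left with
\[
\nabla_VG-lV=q'_\nu/\tau_\nu,\qquad |V|^2+t=S(-\tau_\nu l,p_\nu),\qquad 2G_t-l=0.
\]
Along a subsequence this converges to a resonance system of $\psi$ at level $S(0,p)$. Since $\psi$ is a block, this completes the proof.
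\end{proof}

The next result compares the critical points of $H$ with those of its lift.

\begin{proposition}
\label{comparison}
Suppose that $Z(H,\cdot)$ is finite. Let $\tau_\nu\to0^+$ and $P_\nu=(p_\nu,q_\nu)\to(p,q)$. Put $\overline P=(p,|q|)$ and $m=m_j(\overline P)$. For large $\nu$, the solutions of \eqref{lagrange} for $H_{\tau_\nu}$ at $P_\nu$ can be divided into \emph{outer} and \emph{inner} solutions, as follows:
\begin{itemize}
\item[\textbf{A.}] The outer solutions have total multiplicity at most $Z(H,\overline P)-m$. For each old coordinate, $m_i(P_\nu)\leq m_i(\overline P)$. Every solution which is resonant for a new coordinate is inner.
\smallskip
\item[\textbf{B.}] If $m=0$ there are no inner solutions. If $m>0$, then $q=0$, the inner solutions satisfy $\mu\to0$ uniformly, and they are solutions, with the same multiplicities, of
\begin{equation}
\label{inner}
\mu X+\tau_\nu\nabla\psi(X)=q_\nu,\qquad |X|^2=S_\nu(\mu).
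\end{equation}
Here $S_\nu=S(\cdot,p_\nu)$ converges to $S=S(\cdot,p)$.
\smallskip
\item[\textbf{C.}] Suppose $m>0$ and $\psi$ agrees, near the set $|X|^2=S(0)$, with a quadratic form having distinct eigenvalues. Then the total multiplicity $\Zin$ of the inner solutions is at most $m+2a-2$.
\end{itemize}
\end{proposition}

\begin{proof}
The solutions are bounded, and they accumulate only at solutions for $H_0$ at $(p,q)$. By $(*)$, the latter solutions with $\mu\neq0$ are finite in number and have total multiplicity $Z(H,\overline P)-m$. Choose $c>0$ such that $|\mu|>c$ at all of them. Call a solution outer if $|\mu|>c$, and inner otherwise. Then $\mu\to0$ uniformly on the inner solutions.

Solutions which are resonant for an old coordinate $x_i$ accumulate at solutions resonant for $x_i$, and $\mu\neq0$ there by Lemma \ref{resonant}.A. Solutions which are resonant for a new coordinate have $\mu=O(\tau_\nu)$. Part A now follows from Lemma \ref{semicont}.

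At a limit of inner solutions, $\mu=0$. Hence $q=0$, and $(v,s,\lambda)$ is the admissible solution of the resonance system of $x_j$. In particular $m>0$. Eliminating $(v,s,\lambda)$ from \eqref{base} and \eqref{fibre} gives Part B.

For Part C we use the classical equation for the normals to an ellipsoid. In an eigenbasis, the first equation in \eqref{inner} is $(\mu+\tau_\nu t_i)X_i=q_{\nu,i}$, with $t_1,\dots,t_a$ distinct. We may assume that $I=\{i:q_{\nu,i}\neq0\}$ is independent of $\nu$. Put
\[
R_\nu(\mu)=S_\nu(\mu)-\sum_{i\in I}\frac{q_{\nu,i}^2}{(\mu+\tau_\nu t_i)^2}.
\]
The functions $R_\nu\prod_{i\in I}(\mu+\tau_\nu t_i)^2$ are smooth and converge to $\mu^{2|I|}S$. By Lemmas \ref{semicont} and \ref{resonant}.B, the zeros of $R_\nu$ which tend to $0$ have total multiplicity at most $2|I|+m-2$.

If $\mu$ is not one of the numbers $-\tau_\nu t_i$, eliminating $X$ leaves $R_\nu(\mu)=0$. There is no solution with $\mu=-\tau_\nu t_i$ and $i\in I$. Near $\mu=-\tau_\nu t_i$ with $i\notin I$, elimination leaves $(\mu+\tau_\nu t_i)X_i=0$ and $X_i^2=R_\nu(\mu)$. As in Lemma \ref{resonant}.B, this value of $\mu$ contributes at most $2$ plus the order of $R_\nu$ there. Therefore
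\[
\Zin\leq(2|I|+m-2)+2(a-|I|)=m+2a-2. \qedhere
\]
\end{proof}

\section{A Function on the Six-Sphere Whose Three Focal Sets Have No Common Point}
\label{sixsphere}

For a quadratic form, all marked coordinates are active at $P=0$. In this section we modify a quadratic form so that its three marked coordinates are never active together.

Write points of $\R^7$ as $(y,X_{-1},X_0,X_1)$, where $X_j=(z_j,x_j)\in\R^2$, and mark $x_{-1}$, $x_0$ and $x_1$. Given small $\delta,\varepsilon>0$, put $c_0=1$ and $c_{\pm1}=\varepsilon$, and define
\[
Q=y\sum_jc_jz_j+\tfrac12\big(|X_1|^2-|X_{-1}|^2\big),\qquad g(y)=\frac32\cdot\frac{\delta^2y}{y^2+\delta^2},\qquad \psi_\theta=Q+\theta g(y)|X_0|^2 .
\]
The function $g$ is uniformly small, but $g'(0)>1$. Its effect resembles a finger move in geometric topology: it cuts a thin channel into the middle focal set, and the intersection of the other two passes through this channel.

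\begin{theorem}
\label{gadget}
There are $\delta,\varepsilon>0$ such that:
\begin{itemize}
\item[\textbf{A.}] $\psi_\theta$ is regular for all $\theta\in[0,1]$.
\item[\textbf{B.}] $Z(\psi_\theta,P)\leq60$ for all $\theta\in[0,1]$ and all $P\in\R^7$.
\item[\textbf{C.}] At most two marked coordinates of $\psi_1$ are active at any $P\in\R^7$.
\end{itemize}
\end{theorem}

Put $\gamma_{\pm1}=\pm1$ and $\gamma_0=2\theta g(y)$. For small $\delta$ and real $y$ these three numbers are distinct. Let $e=(1,0)$, and in this section write $P=(p,P_{-1},P_0,P_1)$ with $P_j\in\R^2$. Then $\mu_j=\gamma_j-\lambda$, and \eqref{lagrange} reads
\begin{gather}
(\lambda-\gamma_j)X_j=c_jy\,e-P_j\qquad(j=-1,0,1),\label{eqX}\\
\sum_jc_jz_j+\theta g'(y)|X_0|^2-\lambda y=p,\label{eqy}\\
y^2+\sum_j|X_j|^2=1.\label{eqnorm}
\end{gather}

\begin{proof}[Proof of Part A of Theorem \ref{gadget}]
In the resonance system of $x_j$, use $|X_j|^2=z_j^2+s$ as an unknown in place of $s$. Given $\lambda-\gamma_j=0$, the first component of \eqref{eqX} for the index $j$ determines $y$, and hence $\lambda$. The other two $X_i$ are then determined by \eqref{eqX}. Next, \eqref{eqnorm} determines $|X_j|^2$, and finally \eqref{eqy} determines $z_j$. Each step solves a linear equation with nonzero coefficient, so the solution is unique and simple.
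\end{proof}

\begin{proof}[Proof of Part B of Theorem \ref{gadget}]
We extend the equations to complex variables with $y^2+\delta^2\neq0$, reading $|X_j|^2$ as $z_j^2+x_j^2$. We first show that every real solution is isolated among the complex solutions. Otherwise it lies on an irreducible algebraic curve of complex solutions.

Suppose that $y$ is not constant on this curve. Then there is a sequence of solutions with $y\to\infty$ and $\lambda\to\lambda_\infty\in\C\cup\{\infty\}$. Along it, $\gamma_j\to j$ and $g'(y)=O(y^{-2})$. There are three cases:
\begin{itemize}
\item If $\lambda_\infty=\infty$, then every $X_j$ is $o(y)$ by \eqref{eqX}, contradicting \eqref{eqnorm}.
\item If $\lambda_\infty=j\in\{-1,0,1\}$, the other two $X_i$ are $O(y)$. Then $|X_0|^2=O(y^2)$, using \eqref{eqnorm} when $j=0$. By \eqref{eqy}, $z_j=O(y)$. The first component of \eqref{eqX} now says $c_jy=o(y)$, which is false.
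\item Otherwise, dividing \eqref{eqy} by $y$ and \eqref{eqnorm} by $y^2$ gives
\[
\sum_j\frac{c_j^2}{\lambda_\infty-j}=\lambda_\infty,\qquad 1+\sum_j\frac{c_j^2}{(\lambda_\infty-j)^2}=0.
\]
The imaginary part of the first equation shows that $\lambda_\infty$ is real, contradicting the second.
\end{itemize}

Thus $y$ is a real constant on the curve. Fixing $\lambda$ as well leaves only finitely many solutions. This follows from \eqref{eqX} if $\lambda$ differs from every $\gamma_j$, and from the calculation in Part A otherwise. Hence $\lambda$ takes infinitely many values, and
\[
y^2+\sum_j\frac{|c_jy\,e-P_j|^2}{(\lambda-\gamma_j)^2}=1
\]
holds identically in $\lambda$. Since $y$ and $P$ are real, this forces $y=\pm1$ and $c_jy\,e=P_j$ for all $j$. Then all $X_j$ vanish whenever $\lambda$ differs from the $\gamma_j$, and \eqref{eqy} determines $\lambda$. This contradiction shows that the real solutions are isolated.

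We now move $P$ to a nearby complex regular value whose $x_j$-components are all nonzero. A real solution of multiplicity $\ell$ splits into $\ell$ simple complex solutions. At each of them $\lambda\neq\gamma_j$, so \eqref{eqX} eliminates the $X_j$.

Put $M=\lambda(y^2+\delta^2)-3\theta\delta^2y$, which has bidegree $(2,1)$ in $(y,\lambda)$. We have
\[
\lambda-\gamma_0=\frac{M}{y^2+\delta^2},\qquad g'(y)|X_0|^2=\frac{3\delta^2(\delta^2-y^2)\,|y\,e-P_0|^2}{2M^2}.
\]
Multiplying \eqref{eqy} by $M^2(\lambda^2-1)$ gives a polynomial equation of bidegree at most $(5,5)$. Multiplying \eqref{eqnorm} by $M^2(\lambda^2-1)^2$ gives one of bidegree at most $(6,6)$. Our solutions are distinct isolated common zeros of these polynomials. By B\'ezout's theorem on $\C P^1\times\C P^1$, applied after removing any common factor, there are at most $5\cdot6+5\cdot6=60$ of them.
\end{proof}

\begin{proof}[Proof of Part C of Theorem \ref{gadget}]
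With $\eta=y/\delta$ we have $g'(y)=\frac32(1-\eta^2)/(1+\eta^2)^2$. Therefore, uniformly for real $y$,
\begin{equation}
\label{gbounds}
-\tfrac3{16}\leq g'\leq\tfrac32,\qquad |g|+|yg'|=O(\delta),\qquad |yg|+|y^2g'|=O(\delta^2).
\end{equation}

Fix $\delta$. Suppose that, for a sequence $\varepsilon\to0$, there are points $P$ at which all three coordinates are active. By \eqref{eqX}, $|P_{\pm1}|\leq\varepsilon$ and $P_0=b\,e$ with $|b|\leq1$. By \eqref{eqy}, $p$ is bounded. Passing to a limit, we obtain three solutions of \eqref{eqX}--\eqref{eqnorm} with $\varepsilon=0$, $P_{\pm1}=0$ and common values of $p$ and $b$. They satisfy $\lambda=1$, $\lambda=-1$ and $\lambda=2g(y)$ respectively. We show that this is impossible when $\delta$ is small.

At the solutions with $\lambda=\pm1$, we have $X_0=(z,0)$ with $z=(y-b)/(\lambda-2g(y))$. Equation \eqref{eqy} says $p=z+g'(y)z^2-\lambda y$. Using \eqref{gbounds}, we obtain
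\begin{equation}
\label{thin}
p+\lambda b=g'(y)z^2+2\lambda g(y)z=g'(y)\,b^2+O(\delta^2+\delta|b|).
\end{equation}
The two solutions may have different values of $y$, but any two values of $g'$ differ by at most $27/16$. Subtracting the two instances of \eqref{thin} therefore gives
\[
2|b|\leq\tfrac{27}{16}\,b^2+O(\delta^2+\delta|b|).
\]
Since $|b|\leq1$, it follows that $b=O(\delta^2)$. By \eqref{thin}, $p=O(\delta^2)$ as well.

At the third solution we have $X_{\pm1}=0$, $y=b$ and $|X_0|^2=1-b^2$. Since $z_0\geq-1$ and $b/\delta=O(\delta)$, equation \eqref{eqy} gives
\[
p\geq-1+g'(b)(1-b^2)-2b\,g(b)=\tfrac12+O(\delta^2).
\]
This is a contradiction for small $\delta$. We fix such a $\delta$, and then take $\varepsilon$ sufficiently small.
\end{proof}

The eigenvalues of $Q$ are $-1$, $0$, $1$ and the four roots of $\lambda=\sum c_j^2/(\lambda-j)$. There is one such root in each component of $\R\setminus\{-1,0,1\}$, so all seven eigenvalues are distinct. We can therefore turn Theorem \ref{gadget} into a statement about blocks:

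\begin{corollary}
\label{block}
For every $r>0$ there is a block $\Psi_r$ on $\R^7$, with three marked coordinates, which equals $Q$ near the origin and has the following properties. At each level $\sigma>0$ and each $P$, the solutions of \eqref{lagrange} have total multiplicity at most $60$. If $\sigma\geq r$, at most two marked coordinates are active.
\end{corollary}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put
\[
\Psi_r(\xi)=Q(\xi)+\chi\big(|\xi|^2/r\big)\,g\big(y/|\xi|\big)\,|X_0|^2 .
\]
At level $\sigma>0$ this agrees with $\sigma\psi_\theta(\xi/\sqrt\sigma)$, where $\theta=\chi(\sigma/r)$. The assertions at positive levels follow from Theorem \ref{gadget} and Remark \ref{restriction}. Regularity at level $0$ follows from Example \ref{quadratic}.
\end{proof}

\section{Iterated Lifts and the Sublinear Bound}
\label{iteration}

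A lift by $\Psi_r$ saves nothing on fibres of squared radius less than $r$. By Lemma \ref{resonant}.B, the collapse of a resonant fibre is recorded by an increase in $m_j$. This leads us to the following count:

\begin{definition}[The Weighted Count]
Let $H$ be regular, and give each marked coordinate $x_j$ a \emph{weight} $(\alpha_j,\beta_j)$, a pair of nonnegative integers. We put
\[
W(P)=Z(H,P)+\sum_{x_j\text{ active at }P}\big(\alpha_j+\beta_j\,m_j(P)\big).
\]
We say that $H$ is \emph{bounded by} $B$ if $W(P)\leq B$ for all $P$.
\end{definition}

The weight of $x_j$ is an allowance for the critical points which later lifts along $x_j$ will create. The next result says how large it needs to be.

\begin{proposition}
\label{weights}
Let $H$ be regular and bounded by $B$, let $x_j$ be a marked coordinate, and let $\alpha,\beta\geq0$ be integers. In each case below there is a regular lift of $H$ along $x_j$ which is bounded by $B$, when the old coordinates keep their weights and every new coordinate has weight $(\alpha,\beta)$.
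\begin{itemize}
\item[\textbf{A.}] If $\alpha_j\geq L\alpha+(2L-2)(1+\beta)$ and $\beta_j\geq\beta$, we can lift by a quadratic form on $\R^L$ with all $L$ coordinates marked.
\smallskip
\item[\textbf{B.}] If $\alpha_j\geq58(1+\beta)$ and $\beta_j\geq\alpha+\beta$, we can lift by $\Psi_r$ for some $r>0$.
\end{itemize}
\end{proposition}

\begin{proof}
In Part A we use the block $\psi=\frac12\sum_{i=1}^L iX_i^2$. In Part B we use $\psi=\Psi_r$, with $r$ chosen so that $H$ satisfies
\begin{equation}
\label{slack}
W(P)\leq B-\beta_j\qquad\text{whenever $x_j$ is active at $P$ and }0<S(0,p)<r.
\end{equation}
To see that $r$ exists, suppose there are points $P_\nu$ at which $x_j$ is active, with $0<S(0,p_\nu)\to0$ and $W(P_\nu)>B-\beta_j$. These points are bounded, so we may assume $P_\nu\to P$. Then $x_j$ is active at $P$ and $S(0,p)=0$. By Lemma \ref{resonant}.B, $m_j(P)\geq3$, whereas $m_j(P_\nu)=2$. By Lemma \ref{semicont}, $Z$ and the other $m_i$ are at least as large at $P$ as at $P_\nu$ for large $\nu$. Thus $W(P)\geq W(P_\nu)+\beta_j>B$, a contradiction.

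With $\psi$ now fixed, $H_\tau$ is regular for small $\tau$ by Proposition \ref{regularlift}. Suppose there are $\tau_\nu\to0$ and points $P_\nu$ at which the weighted count $W_\nu$ of $H_{\tau_\nu}$ exceeds $B$. We pass to subsequences freely. Since $B\geq2$, Lemma \ref{far} shows that the $P_\nu$ are bounded. We may therefore apply Proposition \ref{comparison}, and we use its notation.

If $m=0$, that proposition gives $W_\nu(P_\nu)\leq W(\overline P)\leq B$. So we assume $m>0$. Let $E$ be the number of new coordinates active at $P_\nu$. By Lemma \ref{resonant}.A, the numbers $m_i(P_\nu)$ for the new coordinates have sum at most $\Zin$. Therefore
\begin{equation}
\label{balance}
W_\nu(P_\nu)\leq W(\overline P)+\Delta,\qquad \Delta=(1+\beta)\Zin+E\alpha-(1+\beta_j)m-\alpha_j.
\end{equation}

In Part A, we have $E\leq L$, and $\Zin\leq m+2L-2$ by Proposition \ref{comparison}.C. Hence $\Delta\leq0$, which is a contradiction.

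In Part B, the hypotheses give
\begin{equation}
\label{delta}
\Delta\leq(1+\beta)(\Zin-m-58)+(E-m)\alpha.
\end{equation}
If $S(0)=0$, then $m\geq3\geq E$. Also $\Zin\leq m+12$ by Proposition \ref{comparison}.C, because $\Psi_r=Q$ near the origin. Again $\Delta\leq0$.

It remains to treat $S(0)>0$. Then $m=2$, and $|X|$ is bounded away from zero on the inner solutions. There are two possibilities:
\begin{itemize}
\item $|q_\nu|/\tau_\nu\to\infty$. Put $\mu=-|q_\nu|\,l$ and divide the first equation of \eqref{inner} by $|q_\nu|$. The inner solutions $(X,l)$ are bounded, and the systems converge to $-lX=u$, $|X|^2=S(0)$, where $u$ is a unit vector. By Lemma \ref{semicont}, $\Zin\leq2$, and hence $E\leq1$.
\smallskip
\item $q_\nu/\tau_\nu$ converges. Put $\mu=-\tau_\nu l$ and divide by $\tau_\nu$. The inner solutions are again bounded, and the systems converge to \eqref{lagrange} for $\Psi_r$ at level $S(0)$. Limits of resonant solutions are resonant. By Lemma \ref{semicont} and Corollary \ref{block}, $\Zin\leq60$, and $E\leq2$ if $S(0)\geq r$.
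\end{itemize}
By \eqref{delta}, we have $\Delta\leq0$ when $S(0)\geq r$. When $0<S(0)<r$, we have $\Delta\leq\alpha\leq\beta_j$, and $W(\overline P)\leq B-\beta_j$ by \eqref{slack}. In both cases \eqref{balance} gives $W_\nu(P_\nu)\leq B$, a contradiction.
\end{proof}

The main theorem follows by alternating the two kinds of lift.

\begin{proof}[Proof of Theorem \ref{main}]
Given $n\geq3$, choose $d\geq0$ so that $t=n/600^d$ lies in $[3,1800)$, and put $A=\lceil t\rceil$. Define weights by
\[
(\alpha^{(0)},\beta^{(0)})=(2A-2,\,0),
\]
\[
\alpha^{(k+1)}=398\,\alpha^{(k)}+11998\,(1+\beta^{(k)}),\qquad \beta^{(k+1)}=\alpha^{(k)}+\beta^{(k)}.
\]

The recursion is chosen for the following reason. If $\alpha'=58(1+\beta^{(k)})$ and $\beta'=\alpha^{(k)}+\beta^{(k)}$, then $\alpha^{(k+1)}=200\alpha'+398(1+\beta')$ and $\beta^{(k+1)}=\beta'$. By Proposition \ref{weights}.A, a marked coordinate of weight $(\alpha^{(k+1)},\beta^{(k+1)})$ can be replaced by $200$ marked coordinates of weight $(\alpha',\beta')$. By Proposition \ref{weights}.B, each of these can be replaced in turn by four unmarked coordinates and three marked ones of weight $(\alpha^{(k)},\beta^{(k)})$. Altogether, one marked coordinate is replaced by $600$ marked and $800$ unmarked coordinates. Regularity and the bound on $W$ are preserved.

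We start with $H=0$ on $\R$, with its one coordinate marked and given weight $(\alpha^{(d)},\beta^{(d)})$. This function is regular, and \eqref{lagrange} always has exactly two simple solutions. It is therefore bounded by
\[
B=2+\alpha^{(d)}+2\beta^{(d)}.
\]
We apply the replacement above to every marked coordinate, one at a time, for $d$ rounds. The result is a regular function bounded by $B$, with $600^d$ marked coordinates of weight $(2A-2,0)$. It is defined on a space of dimension
\[
n_d=600^d+800\cdot\frac{600^d-1}{599}\leq3\cdot600^d\leq n.
\]

By Proposition \ref{weights}.A, each marked coordinate can finally be replaced by any number of coordinates between $1$ and $A$, of weight $(0,0)$. This reaches every dimension from $n_d$ to $n_d+(A-1)600^d$, and the latter is at least $A\cdot600^d\geq n$. We thus obtain a smooth function $H$ on $\R^n$ with $Z(H,P)\leq B$ for all $P$.

To estimate $B$, put $u_k=\alpha^{(k)}+29(1+\beta^{(k)})$. Then
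\[
u_{k+1}=427\,\alpha^{(k)}+12027\,(1+\beta^{(k)})\leq427\,u_k,\qquad u_0=2A+27\leq2t+29.
\]
We have $427<600^{0.95}$. We also have $2t+29\leq13\,t^{0.95}$ on $[3,1800]$, because this holds at the endpoints and the right-hand side is concave. Therefore
\[
B\leq u_d\leq(2t+29)\,427^d\leq13\,(t\cdot600^d)^{0.95}=13\,n^{0.95}.
\]

The inequality $\sup_PZ(H,P)\leq B$ persists under small perturbations of $H$. Indeed, if $H_\nu\to H$ and $Z(H_\nu,P_\nu)>B$, then Lemma \ref{far} shows that the $P_\nu$ are bounded, and Lemma \ref{semicont} gives a contradiction at a limit point. In particular, we may take $H$ to be a polynomial.

Let $h$ be its restriction to $S^{n-1}$. For small $\eta$, the body $K$ with support function $1+\eta h$ has real-analytic, positively curved boundary, and it tends to the unit ball as $\eta\to0$. Proposition \ref{support} gives $N(K,P)\leq B$ for every $P$, which is Part A. Bodies close to $K$ have support functions $1+\eta\tilde h$ with $\tilde h$ close to $h$, so the persistence just proved gives Part B.
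\end{proof}

\begin{remark}
In moderate dimensions a shorter construction gives a better estimate. Start on $\R$ with weight $(58,2A-2)$, apply Proposition \ref{weights}.B once, and then apply Proposition \ref{weights}.A to the three marked coordinates. This gives $\mathcal N(n)\leq4\lceil(n-4)/3\rceil+56$ for $n\geq7$, which is less than $2n$ for all $n\geq81$.
\end{remark}

We do not expect the exponent $0.95$ to be optimal. It reflects the B\'ezout bound in Theorem \ref{gadget}.B, and the quadratic lifts which we inserted to keep collapsed fibres rare. Theorem \ref{main} leaves open whether $\mathcal N(n)$ tends to infinity at all. It would also be interesting to find the smallest dimension in which $\mathcal N(n)<2n$.

\end{document}
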